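\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[McKean's theorem on K\"ahler manifolds]{A sharp McKean theorem for K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete simply connected K\"ahler manifold of complex dimension $m\geq 2$ with sectional curvature at most $-1$ has bottom of spectrum at least $m^{2}$, the value for complex hyperbolic space. The proof rests on a sharp integral estimate for harmonic functions. We also obtain sharp comparison theorems for the volume and first eigenvalue of balls, a sharp spectral bound for $(k,0)$-forms with $k\leq m-2$, and rigidity for universal covers of compact manifolds.
\end{abstract}

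\maketitle

\section{Introduction}

This paper concerns harmonic functions and the spectrum of K\"ahler manifolds of negative curvature. On a complete Riemannian manifold $(M^{n},g)$, the bottom of the spectrum of the Laplacian is
\begin{equation*}
\lambda_{1}(M)=\inf_{\phi\in C_{0}^{\infty}(M)}\frac{\int_{M}|\nabla\phi|^{2}}{\int_{M}\phi^{2}}.
\end{equation*}
If $M$ is simply connected and has sectional curvature $K\leq -1$, then McKean's theorem \cite{Mc} states that
\begin{equation}
\lambda_{1}(M)\geq\frac{(n-1)^{2}}{4}.  \label{Mc}
\end{equation}
Equality holds on the hyperbolic space $\mathbb{H}^{n}$. By theorems of G\"unther \cite{Gu} and Cheng \cite{C}, the volume and the first Dirichlet eigenvalue of a geodesic ball are also bounded below by their values on $\mathbb{H}^{n}$. All three results follow from the Laplacian comparison theorem.

Suppose now that $M$ is K\"ahler, of complex dimension $m\geq 2$. The natural model is then the complex hyperbolic space $\mathbb{CH}^{m}$ of holomorphic sectional curvature $-4$. It has $-4\leq K\leq -1$ and $\lambda_{1}=m^{2}$, while (\ref{Mc}) gives only $(m-\frac12)^{2}$. This leads to the problem of whether
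\begin{equation}
\lambda_{1}(M)\geq m^{2}  \label{Sharp}
\end{equation}
on every complete simply connected K\"ahler manifold with $K\leq -1$.

The known way to use the K\"ahler condition here is Gromov's K\"ahler hyperbolicity \cite{G}, for which Cho, Choi and Lee \cite{CCL} recently found explicit constants. Combined with the Rauch comparison theorem, it gives $\lambda_{1}(M)\geq m^{2}/4$. Cho and Choi \cite[Section 4]{CC} point out that this is weaker than (\ref{Mc}), and ask whether a K\"ahler version of Rauch's theorem could sharpen it. One difficulty is that $K\leq -1$ does not force the holomorphic sectional curvature to be at most $-4$. In fact, the Laplacian comparison with $\mathbb{CH}^{m}$ fails even locally, as we show at the end of Section \ref{S1}.

A similar failure occurs under the lower bound $\mathrm{Ric}\geq -2(m+1)$. There Munteanu \cite{M}, and later Munteanu and L. Wang \cite{MW}, obtained sharp upper bounds for the spectrum from integral estimates for harmonic functions. Their idea is to integrate the complex Hessian by parts separately from the rest of the Hessian. This step produces no curvature term, so it remains available under an upper curvature bound. We use it to prove (\ref{Sharp}).

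Let $B(t)$ be the geodesic ball of radius $t$ about a point $o\in M$. Let $\mathbb{B}(t)$ be a ball of radius $t$ in $\mathbb{CH}^{m}$, whose volume is
\begin{equation*}
V(t)=\frac{\pi^{m}}{m!}\sinh^{2m}t.
\end{equation*}
Our first result is the following integral estimate.

\begin{theorem}
\label{A}Let $(M,g)$ be a K\"ahler manifold of complex dimension $m\geq 2$. Assume that $R$ is less than the injectivity radius at $o$ and that $K\leq -1$ on $B(R)$. Then for any harmonic function $u$ on $B(R)$, the quotient
\begin{equation*}
\frac{1}{V(t)}\int_{B(t)}u^{2}
\end{equation*}
is nondecreasing for $0<t\leq R$. In particular $\mathrm{Vol}(B(R))\geq V(R)$, with equality if and only if $B(R)$ is isometric to $\mathbb{B}(R)$.
\end{theorem}

The proof applies the integration by parts for the complex Hessian to the solution of $\Delta v=u$ with zero boundary values. The boundary term involves only the Levi form. It does not involve the second fundamental form in the direction $J\nabla r$, where $r$ is the distance to $o$, and this is the only direction in which the Riemannian Hessian comparison is not sharp on $\mathbb{CH}^{m}$. The boundary identity and the case $u=1$ of Proposition \ref{P} below are due to X. Wang \cite{W}, and in $\mathbb{C}^{m}$ to Martino and Montanari \cite{MM}. The passage from $v$ to $u$ is an instance of Fichera's duality \cite{F}.

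Volume growth does not bound the spectrum from below. However, Theorem \ref{A} holds for all harmonic functions, and this is enough for our main result.

\begin{theorem}
\label{B}Under the assumptions of Theorem \ref{A}, the first Dirichlet eigenvalues satisfy
\begin{equation*}
\lambda_{1}(B(R))\geq\lambda_{1}(\mathbb{B}(R)),
\end{equation*}
with equality if and only if $B(R)$ is isometric to $\mathbb{B}(R)$. Consequently, any complete simply connected K\"ahler manifold of complex dimension $m\geq 2$ with $K\leq -1$ has
\begin{equation*}
\lambda_{1}(M)\geq m^{2}.
\end{equation*}
\end{theorem}

To prove this, we use Hadamard's variational formula to write the first eigenfunction as a superposition of functions harmonic on concentric balls. Such a decomposition was used by Hedenmalm and Nieminen \cite{HN} to study the Gaussian free field. Theorem \ref{A} bounds the inner products of the pieces by the corresponding quantities on $\mathbb{CH}^{m}$. By H\"older's inequality, as in \cite[Section 3]{MW}, Theorem \ref{B} also gives the sharp bound $\lambda_{1,p}(M)\geq(2m/p)^{p}$ for the $p$-Laplacian, for all $p\geq 2$.

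The method extends to differential forms. Denote by $\lambda_{1}^{k,0}(M)$ the bottom of the spectrum of $dd^{\ast}+d^{\ast}d$ on forms of type $(k,0)$. Gromov \cite{G} proved that it is positive for $k<m$, and explicit lower bounds are given in \cite{CCL}. On $\mathbb{CH}^{m}$ it equals $(m-k)^{2}$, see \cite{Pe}. The next result is therefore sharp.

\begin{theorem}
\label{D}Let $(M,g)$ be a complete simply connected K\"ahler manifold of complex dimension $m\geq 2$, with $K\leq -1$. Then
\begin{equation*}
\lambda_{1}^{k,0}(M)\geq(m-k)^{2}
\end{equation*}
for any $0\leq k\leq m-2$.
\end{theorem}

Our argument does not cover $k=m-1$ or forms of general mixed type.

Lastly, we study equality in (\ref{Sharp}) when $M$ covers a compact manifold. In this case the volume entropy is defined by $h(M)=\lim_{t\rightarrow\infty}t^{-1}\ln\mathrm{Vol}(B(t))$.

\begin{theorem}
\label{E}Let $(M,g)$ be the universal cover of a compact K\"ahler manifold of complex dimension $m\geq 2$, with $K\leq -1$. Then
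\begin{equation*}
\lambda_{1}(M)\geq m^{2}\quad\text{and}\quad h(M)\geq 2m.
\end{equation*}
Equality holds in either one if and only if $M$ is isometric to $\mathbb{CH}^{m}$.
\end{theorem}

This is the counterpart, for upper curvature bounds, of Munteanu's characterization of $\mathbb{CH}^{m}$ in \cite{M2}. For Riemannian metrics with $K\leq -1$ on a manifold homotopy equivalent to a compact quotient of $\mathbb{CH}^{m}$, the entropy bound and its equality case are due to Pansu \cite{Pa} and Hamenst\"adt \cite{Ha}. Theorem \ref{E} replaces that topological assumption by the K\"ahler condition.

Section \ref{S1} contains the integral estimate of Theorem \ref{A}. We deduce Theorem \ref{B} from it in Section \ref{S2}, and treat differential forms in Section \ref{S3}. The rigidity statement of Theorem \ref{E} is proved in Section \ref{S4}.

\section{An integral estimate for harmonic functions\label{S1}}

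Throughout, $(M,g)$ is a K\"ahler manifold of complex dimension $m\geq 2$. Given an orthonormal frame with $e_{2\alpha}=Je_{2\alpha-1}$, Greek indices refer to the unitary frame
\begin{equation*}
Z_{\alpha}=\frac{1}{\sqrt{2}}\left(e_{2\alpha-1}-\sqrt{-1}\,e_{2\alpha}\right),
\end{equation*}
and repeated indices are summed. With this normalization $\Delta v=2v_{\alpha\bar{\alpha}}$.

Let $\Omega\subset M$ be a relatively compact domain with smooth boundary, outward unit normal $\nu$, and second fundamental form $\mathrm{II}(X,Y)=\langle\nabla_{X}\nu,Y\rangle$. On $\partial\Omega$ we always take $e_{1}=\nu$. Vectors orthogonal to $\nu$ and $J\nu$ are called horizontal. We denote the trace of $\mathrm{II}$ on the horizontal space by
\begin{equation*}
H_{b}=\sum_{i=3}^{2m}\mathrm{II}(e_{i},e_{i}).
\end{equation*}
The following inequality requires no curvature assumption.

\begin{proposition}
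\label{P}Assume that $H_{b}>0$ on $\partial\Omega$. Then any harmonic function $u\in C^{\infty}(\overline{\Omega})$ satisfies
\begin{equation}
\int_{\Omega}u^{2}\leq\frac{m-1}{m}\int_{\partial\Omega}\frac{u^{2}}{H_{b}}.  \label{a1}
\end{equation}
\end{proposition}

\begin{proof}
Let $v$ solve $\Delta v=u$ in $\Omega$ and $v=0$ on $\partial\Omega$. Consider
\begin{equation*}
X_{\bar{\beta}}=v_{\alpha\bar{\alpha}}v_{\bar{\beta}}-v_{\alpha\bar{\beta}}v_{\bar{\alpha}}.
\end{equation*}
Since the metric is K\"ahler, $v_{\alpha\bar{\beta}\beta}=v_{\beta\bar{\beta}\alpha}$. The third derivatives in the divergence therefore cancel, and
\begin{equation*}
X_{\bar{\beta}\beta}=\frac{1}{4}(\Delta v)^{2}-|v_{\alpha\bar{\beta}}|^{2}.
\end{equation*}
On $\partial\Omega$ we have $v_{\bar{1}}=v_{\nu}/\sqrt{2}$ and $v_{\bar{\alpha}}=0$ for $\alpha\geq 2$. Moreover, $\nabla^{2}v=v_{\nu}\,\mathrm{II}$ on tangent vectors. Hence
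\begin{equation*}
\langle X_{\bar{\beta}}Z_{\beta},\nu\rangle=\frac{1}{\sqrt{2}}X_{\bar{1}}=\frac{1}{2}v_{\nu}\sum_{\alpha\geq 2}v_{\alpha\bar{\alpha}}=\frac{1}{4}H_{b}v_{\nu}^{2}.
\end{equation*}
The divergence theorem gives
\begin{equation}
\int_{\partial\Omega}H_{b}v_{\nu}^{2}=\int_{\Omega}\left((\Delta v)^{2}-4|v_{\alpha\bar{\beta}}|^{2}\right).  \label{a2}
\end{equation}
As $|v_{\alpha\bar{\beta}}|^{2}\geq\frac{1}{m}(v_{\alpha\bar{\alpha}})^{2}=\frac{1}{4m}u^{2}$, it follows that
\begin{equation}
\int_{\partial\Omega}H_{b}v_{\nu}^{2}\leq\frac{m-1}{m}\int_{\Omega}u^{2}.  \label{a3}
\end{equation}
On the other hand, $u$ is harmonic and $v$ vanishes on the boundary, so Green's formula yields
\begin{equation*}
\left(\int_{\Omega}u^{2}\right)^{2}=\left(\int_{\partial\Omega}uv_{\nu}\right)^{2}\leq\int_{\partial\Omega}\frac{u^{2}}{H_{b}}\int_{\partial\Omega}H_{b}v_{\nu}^{2}.
\end{equation*}
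Together with (\ref{a3}) this proves (\ref{a1}).
\end{proof}

For the rest of this section and in Section \ref{S2}, we assume that $R$ is less than the injectivity radius at $o$ and that $K\leq -1$ on $B(R)$. The Hessian comparison theorem for the distance $r$ to $o$ gives
\begin{equation}
\nabla^{2}r\geq\coth r\,(g-dr\otimes dr).  \label{a4}
\end{equation}
In particular,
\begin{equation}
H_{b}\geq 2(m-1)\coth t\quad\text{on }\partial B(t).  \label{a5}
\end{equation}
Although (\ref{a4}) is the comparison with real hyperbolic space, equality in (\ref{a5}) characterizes the complex one.

\begin{lemma}
\label{L1}If equality holds in (\ref{a5}) for all $0<t<R$, then $B(R)$ is isometric to $\mathbb{B}(R)$.
\end{lemma}

\begin{proof}
The difference of the two sides of (\ref{a4}) is nonnegative and has zero trace on the horizontal space, so its kernel contains that space. Thus $S=\nabla^{2}r$, viewed as an endomorphism, satisfies
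\begin{equation*}
S\nabla r=0,\qquad SJ\nabla r=\mu J\nabla r,\qquad Se=(\coth r)\,e
\end{equation*}
for all horizontal $e$ and some function $\mu$.

Let $\omega(X,Y)=\langle JX,Y\rangle$ and $\eta=\omega(\nabla r,\cdot)$. Then $d\eta(X,Y)=\omega(SX,Y)+\omega(X,SY)$, that is,
\begin{equation*}
d\eta=2\coth r\,\omega+(\mu-2\coth r)\,dr\wedge\eta.
\end{equation*}
We differentiate this and evaluate on $(\nabla r,e,Je)$, for a horizontal unit vector $e$. Since $d\omega=0$, the result is
\begin{equation*}
0=-\frac{2}{\sinh^{2}r}-2(\mu-2\coth r)\coth r.
\end{equation*}
Hence $\mu=2\coth 2r$. The vector $J\nabla r$ and the horizontal space are parallel along radial geodesics. So in a parallel frame the Jacobi fields vanishing at $o$ are the same as on $\mathbb{CH}^{m}$, and the two metrics agree in normal coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Note that $V'(t)/V(t)=2m\coth t$. By (\ref{a1}) and (\ref{a5}), any harmonic function $u\in C^{\infty}(\overline{B(t)})$ satisfies
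\begin{equation}
\int_{B(t)}u^{2}\leq\frac{m-1}{m}\int_{\partial B(t)}\frac{u^{2}}{H_{b}}\leq\frac{V(t)}{V'(t)}\int_{\partial B(t)}u^{2}.  \label{a6}
\end{equation}
The last integral is the derivative of the first with respect to $t$. This proves the monotonicity.

For $u=1$ the quotient tends to $1$ as $t\rightarrow 0$, so $\mathrm{Vol}(B(R))\geq V(R)$. If equality holds, the quotient is constant. Then (\ref{a6}), and hence (\ref{a5}), is an equality for every $t<R$, and Lemma \ref{L1} applies.
\end{proof}

Let us check that Theorem \ref{A} cannot be obtained from a pointwise comparison. Take $m=2$ and a small $\varepsilon>0$. Let $\mathcal{R}$ be the $(0,4)$ curvature tensor on $\mathbb{C}^{2}$ that has constant holomorphic sectional curvature $-4$ with respect to the Hermitian metric $\mathrm{diag}(1+\varepsilon,1-\varepsilon)$. Denote the K\"ahler form of this metric by $\omega_{\varepsilon}$. If $X,Y$ are orthonormal for the standard metric, then $|\omega_{\varepsilon}(X,Y)-\omega_{0}(X,Y)|\leq\varepsilon$, and so
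\begin{equation*}
\mathcal{R}(X,Y,Y,X)=-(1-\varepsilon^{2})\left(1-\omega_{0}(X,Y)^{2}\right)-4\omega_{\varepsilon}(X,Y)^{2}\leq -1+3\varepsilon^{2}.
\end{equation*}
By adding a quartic term to the flat potential, we find a K\"ahler metric that is standard at the origin and has curvature $(1-4\varepsilon^{2})^{-1}\mathcal{R}$ there. It has $K<-1$ near the origin, but its Ricci curvature in the direction of the second coordinate is $-6+8\varepsilon+O(\varepsilon^{2})$. Now
\begin{equation*}
\Delta r=\frac{3}{r}-\frac{r}{3}\mathrm{Ric}(\nabla r,\nabla r)+O(r^{2}),
\end{equation*}
and $\mathrm{Ric}=-6$ on $\mathbb{CH}^{2}$. Hence in that direction $\Delta r$ is smaller than on $\mathbb{CH}^{2}$ for small $r$.

\section{Spectrum of the Laplacian\label{S2}}

Let $\lambda=\lambda_{1}(B(R))$ and let $f>0$ be a corresponding Dirichlet eigenfunction. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^{2}$ inner product and norm. Functions defined on a ball are extended by zero. We begin by decomposing $f$ into harmonic pieces.

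\begin{lemma}
\label{L2}There are positive harmonic functions $u_{t}\in C^{\infty}(\overline{B(t)})$, depending smoothly on $t\in(0,R)$, such that
\begin{equation}
a(t)^{2}:=\int_{\partial B(t)}u_{t}^{2}=\lambda(f,u_{t})  \label{b1}
\end{equation}
and
\begin{equation}
\|f\|^{2}=\int_{0}^{R}\int_{0}^{R}(u_{s},u_{t})\,ds\,dt,\qquad\lambda\|f\|^{2}=\int_{0}^{R}a(t)^{2}dt.  \label{b2}
\end{equation}
\end{lemma}

\begin{proof}
For $0<t\leq R$ let $v_{t}$ solve
\begin{equation*}
\Delta v_{t}=-\lambda f\ \text{ in }B(t),\qquad v_{t}=0\ \text{ on }\partial B(t).
\end{equation*}
In particular $v_{R}=f$. Pulling back by $y\mapsto\exp_{o}(ty)$ gives a smooth family of uniquely solvable Dirichlet problems on the unit ball. By Schauder theory, $v_{t}(x)$ is smooth in $(t,x)$ up to the boundary.

Put $u_{t}=\partial v_{t}/\partial t$. Differentiating the equation and the boundary condition, we find that $u_{t}$ is harmonic in $B(t)$ and equals $-\partial_{\nu}v_{t}$ on $\partial B(t)$. It is positive by the Hopf lemma and the maximum principle. Green's formula gives
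\begin{equation*}
\lambda(f,u_{t})=-\int_{B(t)}u_{t}\Delta v_{t}=-\int_{\partial B(t)}u_{t}\,\partial_{\nu}v_{t}=\int_{\partial B(t)}u_{t}^{2},
\end{equation*}
which is (\ref{b1}). For $x\neq o$ we have $v_{r(x)}(x)=0$, and therefore
\begin{equation*}
f(x)=\int_{r(x)}^{R}u_{t}(x)\,dt=\int_{0}^{R}u_{t}(x)\,dt.
\end{equation*}
Both identities in (\ref{b2}) now follow from Tonelli's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By (\ref{a6}),
\begin{equation}
\|u_{t}\|^{2}\leq\frac{V(t)}{V'(t)}a(t)^{2}.  \label{b3}
\end{equation}
Let $s\leq t$. Since $u_{s}$ vanishes outside $B(s)$, Theorem \ref{A} applied to $u_{t}$ gives
\begin{equation*}
(u_{s},u_{t})\leq\|u_{s}\|\left(\int_{B(s)}u_{t}^{2}\right)^{\frac12}\leq\left(\frac{V(s)}{V(t)}\right)^{\frac12}\|u_{s}\|\,\|u_{t}\|.
\end{equation*}
Combining this with (\ref{b3}), we obtain for all $s,t\in(0,R)$ that
\begin{equation}
(u_{s},u_{t})\leq V(\min\{s,t\})\frac{a(s)a(t)}{\sqrt{V'(s)V'(t)}}.  \label{b4}
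\end{equation}

Now define a radial function on $\mathbb{B}(R)$ by
\begin{equation*}
\psi(r)=\int_{r}^{R}\frac{a(t)}{\sqrt{V'(t)}}\,dt.
\end{equation*}
From (\ref{b1}) and (\ref{b3}) we have $a(t)^{2}\leq\lambda^{2}\frac{V(t)}{V'(t)}\int_{B(t)}f^{2}$. The integrand is therefore bounded, and $\psi$ is a Lipschitz function vanishing on $\partial\mathbb{B}(R)$. By (\ref{b2}),
\begin{equation*}
\int_{\mathbb{B}(R)}|\nabla\psi|^{2}=\int_{0}^{R}a(t)^{2}dt=\lambda\|f\|^{2}.
\end{equation*}
By (\ref{b4}) and (\ref{b2}),
\begin{align*}
\int_{\mathbb{B}(R)}\psi^{2}&=\int_{0}^{R}\psi(r)^{2}V'(r)\,dr\\
&=\int_{0}^{R}\int_{0}^{R}V(\min\{s,t\})\frac{a(s)a(t)}{\sqrt{V'(s)V'(t)}}\,ds\,dt\geq\|f\|^{2}.
\end{align*}
Thus the Rayleigh quotient of $\psi$ is at most $\lambda$, which proves that $\lambda_{1}(\mathbb{B}(R))\leq\lambda$.

If the two eigenvalues agree, then (\ref{b4}) is an equality almost everywhere. Hence (\ref{b3}) is an equality for almost every $t$, and by continuity for every $t$. As $u_{t}>0$, we see from (\ref{a6}) that equality holds in (\ref{a5}). Lemma \ref{L1} shows that $B(R)$ is isometric to $\mathbb{B}(R)$.

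Finally, if $M$ is complete and simply connected with $K\leq -1$, then its injectivity radius is infinite, and
\begin{equation*}
\lambda_{1}(M)=\lim_{R\rightarrow\infty}\lambda_{1}(B(R))\geq\lambda_{1}(\mathbb{CH}^{m})=m^{2}.\qedhere
\end{equation*}
\end{proof}

\section{Spectrum on differential forms\label{S3}}

In this section $M$ is complete and simply connected, with $K\leq -1$. The Hodge star is an isometry from $(k,0)$-forms onto $(m,m-k)$-forms and commutes with the Laplacian. So we work with $(m,q)$-forms, where $2\leq q\leq m$. We use the Hermitian extension of the Riemannian inner product, for which $|\bar{\partial}r|^{2}=\frac12$. The formal adjoint of $\bar{\partial}$ is denoted by $\vartheta$, and $\|\cdot\|_{t}$ is the $L^{2}$ norm on $B(t)$.

By (\ref{a4}) we have $\nabla^{2}r^{2}\geq 2g$, and the eigenvalues $\ell_{2},\dots,\ell_{m}$ of the Levi form $(r_{\alpha\bar{\beta}})_{\alpha,\beta\geq 2}$ of $\partial B(t)$ are at least $\coth t$. We need three classical facts on the strongly pseudoconvex domain $B(t)$.

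First, H\"ormander's theorem \cite{H,D}, with the weight $r^{2}/t^{2}$, shows that for every $\bar{\partial}$-closed $(m,q)$-form $f\in L^{2}(B(t))$ there is a solution of $\bar{\partial}\zeta=f$ with
\begin{equation}
\|\zeta\|_{t}\leq 2t\|f\|_{t}.  \label{c1}
\end{equation}
The solution of least norm is called canonical. It is orthogonal to $\ker\bar{\partial}$, so it lies in the domain of the Hilbert space adjoint $\bar{\partial}^{\ast}$ and satisfies $\vartheta\zeta=0$.

Second, by Kohn's theorem \cite{FK}, the canonical solution is smooth on $\overline{B(t)}$ whenever $f$ is.

Third, let $\zeta$ be an $(m,q-1)$-form that is smooth on $\overline{B(t)}$ and lies in the domain of $\bar{\partial}^{\ast}$. Write $\zeta_{I}$ for its components in a unitary frame, where $I$ is an increasing multi-index of length $q-1$. The domain condition says that $\zeta_{I}=0$ on $\partial B(t)$ when $1\in I$. In a frame diagonalizing the Levi form, the Morrey--Kohn--H\"ormander formula \cite[Section 1.4]{MaM} reads
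\begin{equation}
\|\bar{\partial}\zeta\|_{t}^{2}+\|\vartheta\zeta\|_{t}^{2}=\|\nabla^{0,1}\zeta\|_{t}^{2}+\int_{\partial B(t)}\sum_{I\not\ni 1}\Big(\sum_{\alpha\in I}\ell_{\alpha}\Big)|\zeta_{I}|^{2}.  \label{c2}
\end{equation}
There is no curvature term, because in this bidegree the curvature of the canonical bundle cancels the Ricci curvature. Formula (\ref{c2}) takes the place of (\ref{a2}), and it leads to the following analogues of (\ref{a3}) and Theorem \ref{A}.

\begin{lemma}
\label{L3}Let $2\leq q\leq m$. If $\zeta$ is as in (\ref{c2}) and $\vartheta\zeta=0$, then
\begin{equation}
q\int_{\partial B(t)}|\zeta|^{2}\leq\|\bar{\partial}\zeta\|_{t}^{2}.  \label{c3}
\end{equation}
If $u$ is a smooth $(m,q)$-form on $B(t)$ with $\bar{\partial}u=0$ and $\bar{\partial}\vartheta u=0$, then
\begin{equation}
\|u\|_{s}\leq e^{-q(t-s)}\|u\|_{t}\quad\text{for }0<s\leq t.  \label{c4}
\end{equation}
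\end{lemma}

\begin{proof}
Each component of $\bar{\partial}\zeta$ is a signed sum of $q$ of the terms $\nabla_{\bar{\alpha}}\zeta_{I}$, and each such term occurs in at most one component. Hence $|\bar{\partial}\zeta|^{2}\leq q|\nabla^{0,1}\zeta|^{2}$. Since $\ell_{\alpha}\geq 1$, formula (\ref{c2}) implies
\begin{equation*}
(q-1)\int_{\partial B(t)}|\zeta|^{2}\leq\left(1-\frac{1}{q}\right)\|\bar{\partial}\zeta\|_{t}^{2}.
\end{equation*}
As $q\geq 2$, this is (\ref{c3}).

For (\ref{c4}), fix $s<t$ and let $\zeta$ be the canonical solution of $\bar{\partial}\zeta=u$ on $B(s)$. It is orthogonal to the $\bar{\partial}$-closed form $\vartheta u$. Integrating by parts and using (\ref{c3}), we get
\begin{equation*}
\|u\|_{s}^{2}=\int_{\partial B(s)}\langle\bar{\partial}r\wedge\zeta,u\rangle\leq\frac{1}{\sqrt{2q}}\|u\|_{s}\left(\int_{\partial B(s)}|u|^{2}\right)^{\frac12}.
\end{equation*}
Thus $\frac{d}{ds}\|u\|_{s}^{2}\geq 2q\|u\|_{s}^{2}$, and (\ref{c4}) follows by integration.
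\end{proof}

We can now solve the $\bar{\partial}$-equation on $M$ with the best constant.

\begin{proposition}
\label{Dbar}Let $2\leq q\leq m$, and let $f\in L^{2}(M)$ be a smooth $\bar{\partial}$-closed $(m,q)$-form. Then there is a solution of $\bar{\partial}\zeta=f$ on $M$ with
\begin{equation*}
\|\zeta\|^{2}\leq\frac{2}{q^{2}}\|f\|^{2}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\zeta_{t}$ be the canonical solution on $B(t)$ and put $E(t)=\|\zeta_{t}\|_{t}^{2}$. By minimality $E$ is nondecreasing, and by (\ref{c1}) it tends to $0$ as $t\rightarrow 0$. It is left continuous: if $t_{i}\uparrow t$, then a weak limit of the $\zeta_{t_{i}}$ solves the equation on $B(t)$, so $E(t)\leq\lim E(t_{i})$.

To estimate $E$ from the right, extend $\zeta_{t}$ to a smooth form $\tilde{\zeta}$ on $M$. The form $f-\bar{\partial}\tilde{\zeta}$ is smooth, $\bar{\partial}$-closed, and zero on $B(t)$. Hence $\|f-\bar{\partial}\tilde{\zeta}\|_{t+\varepsilon}=O(\varepsilon^{3/2})$. Correcting $\tilde{\zeta}$ by means of (\ref{c1}), we find
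\begin{equation*}
E(t+\varepsilon)\leq\|\tilde{\zeta}\|_{t+\varepsilon}^{2}+O(\varepsilon^{3/2})=E(t)+\varepsilon\int_{\partial B(t)}|\zeta_{t}|^{2}+o(\varepsilon).
\end{equation*}
So $E$ is continuous, and by (\ref{c3}) its upper right Dini derivative is everywhere at most $\|f\|^{2}/q$. It follows that $E$ is Lipschitz and that
\begin{equation}
E'(t)\leq\int_{\partial B(t)}|\zeta_{t}|^{2}\quad\text{for almost every }t.  \label{c5}
\end{equation}

Let $\mathcal{K}_{t}$ be the closure in $L^{2}(M)$ of the forms $\bar{\partial}\vartheta\phi$, where $\phi$ is a smooth $(m,q)$-form with compact support in $B(t)$. Let $P_{t}$ be the orthogonal projection onto $\mathcal{K}_{t}$, and set
\begin{equation*}
u_{t}=\mathbf{1}_{B(t)}f-P_{t}f.
\end{equation*}
This is the component of $\mathbf{1}_{B(t)}f$ orthogonal to $\mathcal{K}_{t}$. In particular $(f,u_{t})=\|u_{t}\|^{2}$. Since the spaces $\mathcal{K}_{t}$ increase with $t$, the bounded map $t\mapsto u_{t}\in L^{2}(M)$ is continuous outside a countable set.

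For $\phi$ as above, (\ref{c3}) applies to $\zeta_{t}-\vartheta\phi$, which has the same boundary values as $\zeta_{t}$. Therefore
\begin{equation}
q\int_{\partial B(t)}|\zeta_{t}|^{2}\leq\inf_{\phi}\|f-\bar{\partial}\vartheta\phi\|_{t}^{2}=\|u_{t}\|^{2}.  \label{c6}
\end{equation}

In $B(t)$ we have $\bar{\partial}u_{t}=0$ and $\bar{\partial}\vartheta u_{t}=0$ in the sense of distributions, the second because $u_{t}\perp\mathcal{K}_{t}$. So $u_{t}$ is harmonic, and hence smooth, in $B(t)$. As $u_{s}$ vanishes outside $B(s)$, the estimate (\ref{c4}) gives
\begin{equation*}
|(u_{s},u_{t})|\leq e^{-q|t-s|}\|u_{s}\|\,\|u_{t}\|.
\end{equation*}
Fix $R>0$ and put $U=\int_{0}^{R}u_{t}\,dt$ and $A=\int_{0}^{R}\|u_{t}\|^{2}dt$. Young's convolution inequality yields $\|U\|^{2}\leq\frac{2}{q}A$. Since $A=(f,U)\leq\|f\|\,\|U\|$, we conclude that $A\leq\frac{2}{q}\|f\|^{2}$. By (\ref{c5}) and (\ref{c6}),
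\begin{equation*}
E(R)\leq\frac{A}{q}\leq\frac{2}{q^{2}}\|f\|^{2}.
\end{equation*}
A weak limit of $\zeta_{R}$ as $R\rightarrow\infty$ is the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $q=m-k\geq 2$ and let $\phi$ be a smooth $(m,q)$-form with compact support. Write $\phi=\phi_{1}+\phi_{2}$ in $L^{2}(M)$, with $\phi_{1}\in\ker\bar{\partial}$ and $\phi_{2}\perp\ker\bar{\partial}$. Then $\bar{\partial}\phi_{2}=\bar{\partial}\phi$ and $\vartheta\phi_{2}=0$, so both forms are smooth by elliptic regularity.

Solve $\bar{\partial}\zeta=\phi_{1}$ by Proposition \ref{Dbar}. From $\|\phi_{1}\|^{2}=(\phi_{1},\phi)=(\zeta,\vartheta\phi)$ we get
\begin{equation*}
q^{2}\|\phi_{1}\|^{2}\leq 2\|\vartheta\phi\|^{2}.
\end{equation*}
If $q=m$, then $\phi_{2}=0$. Otherwise $\phi_{2}$ is the solution of least norm of the $\bar{\partial}$-equation with right side $\bar{\partial}\phi$, and Proposition \ref{Dbar} in degree $q+1$ gives
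\begin{equation*}
(q+1)^{2}\|\phi_{2}\|^{2}\leq 2\|\bar{\partial}\phi\|^{2}.
\end{equation*}
Adding these and using the K\"ahler identities, we obtain
\begin{equation*}
q^{2}\|\phi\|^{2}\leq 2\|\bar{\partial}\phi\|^{2}+2\|\vartheta\phi\|^{2}=\|d\phi\|^{2}+\|d^{\ast}\phi\|^{2}.\qedhere
\end{equation*}
\end{proof}

\section{Rigidity for minimal bottom spectrum\label{S4}}

Let $M$ now be the universal cover of a compact K\"ahler manifold $N$ with $K\leq -1$. If $M$ is not $\mathbb{CH}^{m}$, we will show that (\ref{a5}) is strict by a definite amount near every point of every large sphere. The functions $u_{t}$ of Lemma \ref{L2} are positive, so by the Harnack inequality they cannot concentrate away from the set where this happens. This improves the growth rate in Theorem \ref{A}, and with it the bound on $\lambda_{1}(M)$.

For a unit vector $w$ with geodesic $\gamma_{w}$, let $b_{w}$ be the Busemann function
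\begin{equation*}
b_{w}(x)=\lim_{s\rightarrow\infty}\left(d(x,\gamma_{w}(-s))-s\right).
\end{equation*}
It is of class $C^{2}$. Let $S(w)$ be its Hessian at $\gamma_{w}(0)$, acting on $w^{\perp}$. We recall from \cite{HI} that $S(w)$ is continuous in $w$, that $S(w)\geq\mathrm{Id}$, and that along each geodesic
\begin{equation}
S'+S^{2}+\mathrm{Rm}(\cdot,\gamma')\gamma'=0.  \label{d1}
\end{equation}
Since a ball lies inside each of its tangent horoballs, $\nabla^{2}r\geq S(\nabla r)$ on $(\nabla r)^{\perp}$. We also use the minimality of the horospherical foliation of a compact negatively curved manifold \cite{E}: for every $w$, the set $\{\nabla b_{w}(x):b_{w}(x)=0\}$ projects to a dense subset of the unit tangent bundle of $N$.

Let $T(w)\geq 2(m-1)$ be the trace of $S(w)$ on $\{w,Jw\}^{\perp}$, and define
\begin{equation*}
\theta(w)=1-\frac{2(m-1)}{T(w)}.
\end{equation*}
This function is continuous, nonnegative, and invariant under deck transformations. On geodesic spheres $H_{b}\geq T(\nabla r)$. Hence Proposition \ref{P} gives
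\begin{equation}
2m\int_{B(s)}u^{2}\leq\int_{\partial B(s)}\left(1-\theta(\nabla r)\right)u^{2}  \label{d2}
\end{equation}
for any function $u$ harmonic near $\overline{B(s)}$. Below, $B(x,D)$ is the ball of radius $D$ about $x$.

\begin{lemma}
\label{L4}If $M$ is not isometric to $\mathbb{CH}^{m}$, then there is $D>0$ such that
\begin{equation}
\int_{\partial B(s)\cap B(x,D)}\theta(\nabla r)\geq\frac{1}{D}  \label{d3}
\end{equation}
for all $s\geq D$ and all $x\in\partial B(s)$.
\end{lemma}

\begin{proof}
Suppose that (\ref{d3}) fails for every integer $D=i$, at some $s_{i}\geq i$ and $x_{i}\in\partial B(s_{i})$. After passing to a subsequence, there are deck transformations $\sigma_{i}$ such that $d\sigma_{i}(\nabla r(x_{i}))$ converges to a unit vector $w$. The functions $r\circ\sigma_{i}^{-1}-s_{i}$ then converge to $b_{w}$ in $C_{\mathrm{loc}}^{1}$. They have unit gradient, so their zero sets converge locally as $C^{1}$ graphs. It follows that $\theta(\nabla b_{w})$ vanishes on the horosphere $\{b_{w}=0\}$. By minimality and continuity, $\theta\equiv 0$.

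Thus for every unit vector $w$, the nonnegative operator $S(w)-\mathrm{Id}$ has zero trace on $\{w,Jw\}^{\perp}$. So $S(w)e=e$ for all $e$ in this space. The space is parallel along $\gamma_{w}$, and (\ref{d1}) implies
\begin{equation}
\mathrm{Rm}(e,w)w=-e\quad\text{for all }e\perp w,Jw.  \label{d4}
\end{equation}
Consider the holomorphic sectional curvature $\langle\mathrm{Rm}(Jw,w)w,Jw\rangle$ as a function on the unit sphere of a tangent space. Its derivative in the direction $Jw$ is zero. Its derivative in a direction $e\perp w,Jw$ is $4\langle\mathrm{Rm}(Je,w)w,Jw\rangle$, which vanishes by (\ref{d4}). So at each point it is a constant $c$. Totally real planes then have curvature $c/4$, and (\ref{d4}) gives $c=-4$. Hence $M$ is isometric to $\mathbb{CH}^{m}$, a contradiction.
\end{proof}

\begin{lemma}
\label{L5}If $M$ is not isometric to $\mathbb{CH}^{m}$, then there is $\delta>0$ with the following property. For any $t>1$ and any positive harmonic function $u$ on $B(t)$,
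\begin{equation*}
2(m+\delta)\int_{B(s)}u^{2}\leq\int_{\partial B(s)}u^{2}\quad\text{for }0<s\leq t-1.
\end{equation*}
\end{lemma}

\begin{proof}
Let $D$ be as in Lemma \ref{L4}. For $s\leq D$ the claim follows from (\ref{a6}), since $\coth s\geq\coth D>1$. Assume that $D\leq s\leq t-1$. The constants below depend only on $N$ and $D$.

The curvature of $M$ is bounded, so the Cheng--Yau estimate \cite{CY} gives $|\nabla\ln u|\leq C$ on $\overline{B(s)}$. This ball is convex. Therefore $u(x)^{2}\leq C_{1}u(y)^{2}$ for all $x,y\in\partial B(s)$ with $d(x,y)<D$.

Next, the nearest point projection onto $\overline{B(s)}$ is $1$-Lipschitz. Each point of $\partial B(s)\cap B(y,D)$ is the image of the point where its outward normal ray meets $\partial B(y,D)$. Hence
\begin{equation*}
\mathrm{Area}\left(\partial B(s)\cap B(y,D)\right)\leq\mathrm{Area}\left(\partial B(y,D)\right)\leq C_{2}.
\end{equation*}
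We multiply (\ref{d3}) by $u(x)^{2}$, integrate over $x\in\partial B(s)$, and change the order of integration. This gives
\begin{equation*}
\frac{1}{D}\int_{\partial B(s)}u^{2}\leq C_{1}C_{2}\int_{\partial B(s)}\theta(\nabla r)\,u^{2}.
\end{equation*}
The lemma now follows from (\ref{d2}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
The two inequalities follow from Theorems \ref{B} and \ref{A}, and both are equalities on $\mathbb{CH}^{m}$. Assume that $M$ is not isometric to $\mathbb{CH}^{m}$. With $\delta$ as in Lemma \ref{L5}, put
\begin{equation*}
\kappa(\tau)=\exp\left(-m|\tau|-\delta\max\{|\tau|-1,0\}\right),
\end{equation*}
so that $\int_{\mathbb{R}}\kappa<2/m$.

Fix $R>0$ and let $f$, $u_{t}$ and $a(t)$ be as in Lemma \ref{L2}. The logarithmic derivative of $s\mapsto\int_{B(s)}u_{t}^{2}$ is at least $2m$ for $s<t$ by (\ref{a6}), and at least $2(m+\delta)$ for $s\leq t-1$ by Lemma \ref{L5}. Hence
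\begin{equation*}
\int_{B(s)}u_{t}^{2}\leq\kappa(t-s)^{2}\|u_{t}\|^{2}\quad\text{for }s\leq t.
\end{equation*}
Since $\|u_{t}\|^{2}\leq a(t)^{2}/(2m)$ by (\ref{b3}), we obtain
\begin{equation*}
(u_{s},u_{t})\leq\frac{1}{2m}\kappa(t-s)a(s)a(t).
\end{equation*}
By (\ref{b2}) and Young's convolution inequality,
\begin{equation*}
\|f\|^{2}\leq\frac{1}{2m}\left(\int_{\mathbb{R}}\kappa\right)\lambda_{1}(B(R))\|f\|^{2}.
\end{equation*}
The function $\kappa$ does not depend on $R$. Letting $R\rightarrow\infty$, we conclude that
\begin{equation*}
\lambda_{1}(M)\geq 2m\left(\int_{\mathbb{R}}\kappa\right)^{-1}>m^{2}.
\end{equation*}
Finally, the test functions $e^{-cr}$ with $c>h(M)/2$ give the standard bound $\lambda_{1}(M)\leq h(M)^{2}/4$. Hence $h(M)>2m$ as well.
\end{proof}

\end{document}
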